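\documentclass[11pt]{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\abs}[1]{{\left\vert #1 \right\vert}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\CS}{\operatorname{CS}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}

\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}

\begin{document}
\title{Genus one knots have no cosmetic crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the nugatory crossing conjecture, and its extension to generalized crossing changes, for every knot of genus one. The case that remained open was that of trivial Alexander polynomial. For knots of arbitrary genus we prove that no generalized crossing change of order at least $7000$ is cosmetic. The applications include all Whitehead doubles and all three-strand pretzel knots with odd parameters.
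\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

When can a crossing change leave a knot unchanged? Suppose that an oriented knot $K\subset S^3$ pierces a disc $D$ at exactly two points, in opposite directions. One calls $D$ a \emph{crossing disc} and $L=\partial D$ a \emph{crossing circle}. Inserting $n\neq 0$ full twists along $D$ is a \emph{generalized crossing change} of order $\abs{n}$. Ordinary crossing changes are those of order one. The change is \emph{nugatory} if $L$ bounds a disc that misses $K$. It is \emph{cosmetic} if it is not nugatory and yet preserves the oriented knot type. Lin's nugatory crossing conjecture \cite[Problem 1.58]{kirby} predicts that there are no cosmetic changes of order one. The generalized conjecture predicts that there are none of any order.

The conjecture was proved for the unknot by Scharlemann and Thompson \cite{st}, using work of Gabai \cite{gabai2}, for 2-bridge knots by Torisu \cite{torisu}, and for fibered knots by Kalfagianni \cite{kalfagianni}. Extending work of Lidman and Moore \cite{lm}, Lee \cite{lee} recently proved both conjectures for knots whose branched double cover is an L-space. Wang \cite{wang} proved them for crossings whose oriented resolution is a split link.

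For a genus one knot with a cosmetic crossing, Balm and Kalfagianni \cite{bk} showed that the knot is algebraically slice and that its branched double cover has cyclic first homology. They developed this further with Friedl and Powell \cite{bfkp}. Ito \cite{ito} then showed that the Alexander polynomial must be trivial. For knots with trivial Alexander polynomial there were only partial results: a congruence involving the Casson invariant \cite{ito}, and results on certain satellites \cite{bk2}. Our main theorem completes the genus one case.

\begin{named}{Theorem \ref{genusone}}
An oriented knot of genus one admits no cosmetic generalized crossing change of any order.
\end{named}

Our second result has no hypothesis on the knot.

\begin{named}{Theorem \ref{largeorder}}
No oriented knot in $S^3$ admits a cosmetic generalized crossing change of order at least $7000$.
\end{named}

For a fixed non-nugatory crossing circle it was known that only finitely many orders can be cosmetic \cite{kms}; see also \cite{klmwz}. The effective bounds of Futer, Purcell and Schleimer on cosmetic fillings \cite{fps} depend on the systole of the manifold. The point of Theorem \ref{largeorder} is that the bound depends on neither the knot nor the circle. We do not settle the full conjecture: changes of smaller order, including ordinary crossing changes, remain open in general for knots of genus at least two.

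To prove Theorem \ref{genusone} we show that a diffeomorphism realizing a cosmetic change must preserve a genus one Seifert surface, and then the crossing circle. The difficulty is that a knot may have many such surfaces. We control them with a knot invariant that is a sum over incompressible tori, and by intersecting a Seifert surface of the original knot with one of the twisted knot. Theorem \ref{largeorder} comes from a uniform estimate for the variation of volume and Chern--Simons invariant, based on the work of Hodgson and Kerckhoff \cite{hk}. These invariants were used to distinguish Dehn fillings of a fixed manifold in \cite{nz, bhw}. Applications are given in Section \ref{sec:applications}.

We work in the smooth category, and $K\cong K'$ means that $K$ and $K'$ are isotopic as oriented knots. We write $\eta(\cdot)$ for a regular neighborhood and $M_J$ for the exterior of a link $J$.

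\section{Crossing changes and Seifert tori}\label{sec:setup}

In this section we place a hypothetical cosmetic change on a Seifert surface and record what earlier work says about it. A \emph{Seifert torus} is a Seifert surface of genus one. We write $K_j$ for the knot obtained from $K=K_0$ by $j$ full twists along $D$.

From here until the end of Section \ref{sec:genusone} we assume the following, aiming at a contradiction.
\begin{equation}\label{standing}
\text{$K$ has genus one, $L$ is not nugatory, and $K_n\cong K$ for some $n\neq 0$.}
\end{equation}
The first lemma is the argument of \cite[Section 2]{bk}, which works for every $n$.

\begin{lemma}\label{arc}
After shrinking $D$, there is a Seifert torus $S$ for $K$ such that $S\cap D$ is a single non-separating arc $\alpha$ of $S$.
\end{lemma}

\begin{proof}
The manifold $M_{K\cup L}$ is irreducible, since otherwise $L$ would bound a disc in a ball missing $K$. Let $S$ have least genus among the Seifert surfaces of $K$ that miss $L$. By \cite[Corollary 2.4]{gabai2}, $S$ remains norm minimizing in all but at most one Dehn filling of $\partial\eta(L)$. So it gives a minimal genus Seifert surface of $K_0$ or of $K_n$, and hence has genus one.

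The intersection $S\cap D$ contains exactly one arc $\alpha$. Replace $D$ by a thin neighborhood of $\alpha$ in $D$; this moves $L$ by an isotopy in the complement of $K$. If $\alpha$ separated $S$, it would cut off a disc. A neighborhood of that disc would have on its boundary a disc bounded by $L$ and missing $K$.
\end{proof}

Let $H=S\times[-1,1]$ be a thickening of $S$, let $\Sigma=\partial H$, and let $N$ be the closure of $S^3\setminus H$. Then $N$ is irreducible. Let $\tau\colon H\to H$ be a full twist along the disc $\alpha\times[-1,1]$, and put
$$S_j=\tau^j(S\times\{0\}),\qquad \gamma_j=\partial S_j\subset\Sigma .$$
We identify $K_j$ with $\gamma_j$. Thus $N$ is the exterior of the Seifert torus $S_j$ for every $j$. The curve $\gamma_j$ cuts $\Sigma$ into two copies $R_j^+$ and $R_j^-$ of $S_j$, and a curve $b\subset S_j$ has push-offs $b^\pm\subset R_j^\pm$. For $j\in\{0,n\}$ the surfaces $R_j^\pm$ are incompressible in $N$.

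Let $J\subset S$ be the non-separating simple closed curve that misses $\alpha$. We take $\tau$ to be the identity near $J\times[-1,1]$. Then $J\subset S_j$ and $J^\pm\subset R_j^\pm$ for all $j$. Let $x\subset S$ be a curve meeting $\alpha$ and $J$ once each. In the basis $(\tau^j(x),J)$, the Seifert matrix of $S_j$ is
\begin{equation}\label{matrix}
V_j=\begin{pmatrix} r+j & s\\ s' & m\end{pmatrix},\qquad \abs{s-s'}=1 .
\end{equation}
A knot bounding a Seifert torus with Seifert matrix $V$ has Alexander polynomial $1+(\det V)(t-2+t^{-1})$. So $\det V$ equals the coefficient $a_2$ of its Conway polynomial.

\begin{prop}\label{known}
We have $m=0$ and $\Delta_K(t)=1$, and the curve $J$ is knotted.
\end{prop}

\begin{proof}
As in \cite{bk}, the equation $0=\det V_n-\det V_0=nm$ gives $m=0$.

The second claim is Ito's theorem \cite{ito}. It is stated there for $n=\pm1$, so we repeat the computation. Put $d=\det V_0$ and $z=t-2+t^{-1}$. Ohtsuki \cite[Corollary 3.5]{ohtsuki} gives a formula for the reduced 2-loop polynomial $\widehat\Theta$ of a genus one knot. When $m=0$ it is affine in the framing $r+j$, and it yields
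$$\widehat\Theta_{K_n}-\widehat\Theta_{K_0}=\pm n\Big(d\big(2+\tfrac{2d+1}{3}z\big)+4e(1+dz)\Big),$$
where $e$ is an integer that does not depend on the framings. This polynomial must vanish. Its constant term gives $4e=-2d$, and its $z$ term then gives $d(1-4d)=0$. Hence $d=0$.

Suppose that $J$ is unknotted. Since $m=0$, the annulus obtained by cutting $S$ along $\alpha$ is then bounded by the unlink, and the knots $K_j$ are band sums of this unlink that differ by full twists in the band. The band is non-trivial because $K$ is knotted. By \cite[Theorem 1.1]{wang}, adding full twists to a non-trivial band on a split link produces pairwise distinct knots. (The case of the unlink is due to Hedden and Watson \cite{hw}.) This contradicts \eqref{standing}.
\end{proof}

Since $m=0$ and $ss'=0$, one of $J^+$ and $J^-$ has linking number zero with every curve in $H$, and so is null-homologous in $N$. Reversing the orientation of $K$ if necessary, we assume that this curve is $J^+$. Define
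$$\varphi\colon H_1(N)\to\ZZ,\qquad \varphi(y)=\lk(y,J).$$
Then every curve $b\subset S_j$ satisfies
\begin{equation}\label{phi}
\varphi(b^-)=0\qquad\text{and}\qquad \varphi(b^+)=\pm\, b\cdot J ,
\end{equation}
where $b\cdot J$ is the algebraic intersection number in $S_j$.

\section{Obstructions from incompressible tori}\label{sec:tori}

Here we show that $J$ does not link any non-trivial knot exterior that is essentially embedded in $N$. The tool is a knot invariant that varies monotonically under twisting.

\begin{define}
A \emph{knot space} for a knot $C$ is a submanifold $E\subset\operatorname{int}M_C$ that is homeomorphic to the exterior of a non-trivial knot, and whose boundary is incompressible and not boundary parallel in $M_C$. The closure $V_E$ of $S^3\setminus E$ is a solid torus containing $C$. Its meridian $\mu_E$ generates $H_1(E)$. We call $E$ \emph{prime} if the core of $V_E$ is a prime knot.
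\end{define}

We use two standard facts about knot exteriors \cite{js, bz}. First, the boundary of an essential annulus is either meridional, in which case the knot is composite, or has a non-zero integral slope. Second, an essential torus that is not isotopic to a JSJ torus is vertical in a composing space, and bounds the exterior of a composite knot. In particular, $C$ has only finitely many prime knot spaces up to isotopy.

Re-embed $V_E$ in $S^3$ as an unknotted solid torus with one positive full twist, and let $C^E$ be the image of $C$. This adds $\lk(y,\mu_E)\lk(z,\mu_E)$ to the linking number of disjoint curves $y,z\subset V_E$. So if $C$ bounds a Seifert torus $F$ that misses $E$ and has Seifert matrix $V$, then
\begin{equation}\label{reembed}
a_2(C^E)=\det(V+\omega\omega^T),
\end{equation}
where the column vector $\omega$ represents $\lk(\cdot,\mu_E)$ on $H_1(F)$. We obtain a knot invariant by setting
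$$\Phi(C)=\sum_E a_2(C^E),$$
where $E$ runs over the isotopy classes of prime knot spaces for $C$.

\begin{lemma}\label{crossing}
Let $C$ be a genus one knot with $\Delta_C(t)=1$, and let $F$ be a Seifert torus for $C$. If a prime knot space $E$ cannot be isotoped off $F$, then $a_2(C^E)=0$.
\end{lemma}

\begin{proof}
Isotope $T=\partial E$ to meet $F$ minimally. Every curve of intersection is then essential in both surfaces.

Suppose that one of these curves is boundary parallel in $F$. The outermost such curve is parallel to $C$ in $V_E$, and its framing on $T$ is the Seifert framing. A curve of type $(p,q)$ on $T$ has framing $pq$, so this curve is a meridian or a longitude of $V_E$. Then either $C$ is trivial or $T$ is boundary parallel, and both are excluded.

Hence the curves of $F\cap T$ are non-separating and parallel in $F$, and $F\cap E$ is a union of annuli. By minimality these annuli are essential in $E$. As $E$ is prime, their boundary curves represent $k\mu_E$ in $H_1(E)$ for some $k\neq0$.

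Each of the annuli separates $E$. So the pairs of curves that they join do not interleave on $T$, and we can replace the annuli by disjoint boundary parallel annuli, with the same boundaries, in a collar of $T$ in $E$. This gives a Seifert torus $F^*$ for $C$. It misses the knot space $E^*$ obtained from $E$ by deleting the collar.

Let $b$ be the core of a new annulus that reaches deepest into the collar. One push-off of $b$ is isotopic, in the complement of $F^*$, to a curve on $\partial E^*$ representing $k\mu_{E^*}$. Let $V$ be a Seifert matrix of $F^*$, and define $\omega$ using $E^*$. Then $k\omega^T=\pm b^TV$ or $k\omega=\pm Vb$. In either case $V+\omega\omega^T$ is the product of $V$ and a rational matrix. Since $\det V=a_2(C)=0$, the lemma follows from \eqref{reembed}.
\end{proof}

By a \emph{knot space in $N$} we mean a non-trivial knot exterior in $\operatorname{int}N$ whose boundary is incompressible in $N$. For $j\in\{0,n\}$, these are the knot spaces for $K_j$ that miss $S_j$, up to isotopy.

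\begin{prop}\label{vanish}
The homomorphism $\varphi$ vanishes on $H_1(E)$ for every knot space $E$ in $N$.
\end{prop}

\begin{proof}
Let $j\in\{0,n\}$. We first check that two incompressible tori in $N$ that are isotopic in $M_{K_j}$ are isotopic in $N$. By \cite[Proposition 5.4]{waldhausen}, they can be made disjoint, and then equal, by isotopies across product regions bounded by pieces of the two tori. Such a region misses $S_j$, because $S_j$ is connected, misses both tori, and meets $\partial M_{K_j}$.

Together with Lemma \ref{crossing}, this gives
$$\Phi(K_j)=\sum_{E\subset N}a_2(K_j^E),\qquad j\in\{0,n\},$$
where both sums run over the same finite set, namely the isotopy classes in $N$ of prime knot spaces. For $E\subset N$, the vector $\omega$ in \eqref{reembed} does not depend on $j$, and its second entry is $\varphi(\mu_E)$. Since $m=0$, equations \eqref{matrix} and \eqref{reembed} give
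$$0=\Phi(K_n)-\Phi(K_0)=n\sum_{E\subset N}\varphi(\mu_E)^2 .$$
So $\varphi(\mu_E)=0$ for every prime $E$. A composite knot space contains a prime one with a homologous meridian, and the general case follows.
\end{proof}

\section{Ruling out cosmetic crossings in genus one knots}\label{sec:genusone}

We now compare the Seifert tori of $K_0$ with those of $K_n$, and prove the main theorem. Companions and the regions between disjoint Seifert tori were studied in detail, for a single hyperbolic knot, by Valdez-S\'anchez \cite{valdez}. We prove what we need directly. Throughout this section $j\in\{0,n\}$ and $\epsilon\in\{+,-\}$.

\begin{define}
Let $W\subset S^3$ be a compact 3-manifold and $b\subset\partial W$ a simple closed curve. A \emph{companion} of $b$ in $W$ is a submanifold $U\subset W$ such that $\partial U$ is a torus, $U\cap\partial W$ is an annular neighborhood of $b$, and $b$ does not generate $\pi_1(U)$.
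\end{define}

\begin{lemma}\label{companion}
Let $b$ be a non-separating simple closed curve on $S_j$, and let $U$ be a companion of $b^\epsilon$ in $N$.
\begin{enumerate}
\item The curve $b$ is not isotopic to $J$ on $S_j$.
\item If $\epsilon=-$, then $\varphi$ vanishes on $H_1(U)$.
\item If $\epsilon=+$, then $U$ is a solid torus and $\abs{b\cdot J}\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $b^\epsilon$ is essential in $N$. So if $U$ is a solid torus, then $b^\epsilon$ winds $p\geq2$ times around it. If $U$ is not a solid torus, then a slightly shrunken copy of $U$ is a knot space in $N$, since a compression of its boundary would place $U$ in a ball in $N$. In that case $\varphi$ vanishes on $H_1(U)$ by Proposition \ref{vanish}.

(1) The framing of $J^\epsilon$ on $\Sigma$ is $m=0$. A curve winding $p\geq 2$ times on the boundary of a solid torus has non-zero framing. So if $b=J$, then $U$ is a knot space and $J^\epsilon$ is its meridian or its longitude. In the first case $J$ is unknotted, contrary to Proposition \ref{known}. In the second case $\varphi(\mu_U)=\pm1$, contrary to Proposition \ref{vanish}.

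(2) Only the solid torus case remains. There $p$ times a generator of $H_1(U)$ is $b^-$, and $\varphi(b^-)=0$ by \eqref{phi}.

(3) By (1) and \eqref{phi} we have $\varphi(b^+)=\pm b\cdot J\neq0$. Hence $U$ is a solid torus and $p$ divides $b\cdot J$.
\end{proof}

A \emph{spanning torus} for $\gamma_j$ is a once-punctured torus $F$ properly embedded in $N$ with $\partial F=\gamma_j$. It is a Seifert torus for $K_j$, so it is incompressible. It cuts $N$ into two pieces $W^\pm$ with $\partial W^\pm=F\cup R_j^\pm$. We call $F$ \emph{essential} if it is parallel to neither $R_j^+$ nor $R_j^-$.

A \emph{product disc} in $W^\epsilon$ is a properly embedded disc whose boundary consists of an essential arc $\delta\subset R_j^\epsilon$ and an arc in $F$. The second arc is also essential, since $R_j^\epsilon$ is incompressible. The \emph{curve} of the disc is the non-separating curve $b\subset S_j$ for which $b^\epsilon$ misses $\delta$. Cutting $W^\epsilon$ along the disc leaves a manifold $U$ with torus boundary. The group $H_1(W^\epsilon)$ is generated by the images of $H_1(U)$ and $H_1(R_j^\epsilon)$, and exactly one of the following holds.
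\begin{itemize}
\item[(P1)] The curve $b^\epsilon$ generates $\pi_1(U)$. Then $U$ is a solid torus, $W^\epsilon$ is a product, and $F$ is parallel to $R_j^\epsilon$.
\item[(P2)] The manifold $U$ provides a companion in $W^\epsilon$ for $b^\epsilon$, and also one for a non-separating curve of $F$.
\end{itemize}

The next lemma is the key step.

\begin{lemma}\label{rectangle}
Let $F$ and $F'$ be essential spanning tori for $\gamma_0$ and $\gamma_n$, respectively. Then one of the two pieces $W^\pm$ cut off by $F$ contains a product disc whose curve $b$ satisfies $\abs{b\cdot J}=1$. The same holds with the roles of $0$ and $n$ exchanged.
\end{lemma}

\begin{proof}
The curve $\gamma_n$ is obtained from $\gamma_0$ by $n$ Dehn twists along $\partial(\alpha\times[-1,1])$, which meets $\gamma_0$ essentially in two points. So $\gamma_0$ and $\gamma_n$ have geometric intersection number $4\abs{n}$. Put them in minimal position by an isotopy that avoids $J^\pm$. Then every arc of $\gamma_n\cap R_0^\pm$ is essential in $R_0^\pm$ and misses $J^\pm$, and likewise for $\gamma_0\cap R_n^\pm$. Make $F$ and $F'$ transverse, and remove inessential circles of intersection. The intersection contains exactly $2\abs{n}$ arcs.

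\smallskip
\emph{Step 1: every arc of $F\cap F'$ is essential in both surfaces.} An outermost inessential arc in $F'$ would cut off a product disc in some $W^\epsilon$, with curve $J$. Lemma \ref{companion}(1) excludes (P2), and the essentiality of $F$ excludes (P1). The argument for $F$ is symmetric.

\smallskip
\emph{Step 2: two of the arcs are parallel in $F'$.} A once-punctured torus carries at most three disjoint, pairwise non-parallel essential arcs. The number of arcs is even and positive. So if no two were parallel, there would be exactly two, and their complement in $F'$ would be a single disc. This is impossible, because the two sides of each arc lie in different pieces $W^\pm$.

Two adjacent parallel arcs cut off a rectangle $Q\subset F'$, properly embedded in some $W=W^\epsilon$. Write $R=R_0^\epsilon$. The boundary of $Q$ consists of two essential arcs $\alpha_1,\alpha_2\subset R$ that miss $J^\epsilon$, and two essential arcs $\beta_1,\beta_2\subset F$. In particular $\partial Q$ is essential in $\partial W$.

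\smallskip
\emph{Step 3: construction of the product disc.} The arcs $\alpha_1$ and $\alpha_2$ are parallel. They cut $R$ into a rectangle and an annulus $A$ with core $J^\epsilon$. Their endpoints divide $\gamma_0$ into four arcs $g_1,h_1,g_2,h_2$, in this cyclic order, where the boundary circles of $A$ are $\alpha_1\cup g_1$ and $\alpha_2\cup g_2$.

Since $\partial Q$ is connected, each $\beta_i$ joins an endpoint of $\alpha_1$ to an endpoint of $\alpha_2$. There are two possibilities.
\begin{itemize}
\item After renumbering, $\partial\beta_i=\partial h_i$. Then the endpoints of $\beta_1$ and $\beta_2$ do not alternate on $\gamma_0$, so the two arcs are parallel in $F$. They cobound a rectangle whose other sides are $g_1$ and $g_2$.
\item The endpoints alternate. Then $\beta_1\cup\beta_2$ cuts $F$ into a single disc.
\end{itemize}
In both cases some arc $\beta\subset F$ joins $g_1$ to $g_2$ and misses $Q$.

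Cut $W$ along $Q$, and let $U$ be the component containing $A$. Its boundary is a torus, which contains $\beta$. By Lemma \ref{companion}(1), $J^\epsilon$ generates $\pi_1(U)$. So $U$ is a solid torus whose meridian meets $J^\epsilon$ once.

Close up $\beta$ with a spanning arc $\delta$ of $A$. The resulting curve on $\partial U$ meets $J^\epsilon$ once. After twisting $\delta$ around $J^\epsilon$ a suitable number of times, it is therefore a meridian of $U$. The disc it bounds is a product disc in $W$. As $\delta$ meets $J^\epsilon$ once, the curve $b$ of this disc satisfies $\abs{b\cdot J}=1$.

\smallskip
Nothing in the argument distinguishes $0$ from $n$, so the last claim also holds.
\end{proof}

\begin{define}
A Seifert torus $F$ is \emph{clean} if no non-separating curve on the positive side of $F$ has a companion in the exterior of $F$.
\end{define}

Scharlemann and Thompson \cite{st2} proved that any two minimal genus Seifert surfaces of a knot are joined by a sequence of such surfaces in which consecutive terms have disjoint interiors; see also \cite{kakimizu}. Hence, if $K$ has two non-isotopic Seifert tori, then both $\gamma_0$ and $\gamma_n$ have essential spanning tori.

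\begin{lemma}\label{clean}
If $K$ has two non-isotopic Seifert tori, then $S_0$ and $S_n$ are clean.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $S_0$. Suppose that $b^+\subset R_0^+$ has a companion $U$ in $N$. By Lemma \ref{companion}, $U$ is a solid torus and $\varphi(b^+)\neq0$. Let $W^+$ be the union of $U$ and a collar of $R_0^+$. Its frontier is a spanning torus $F$ for $\gamma_0$. The map $H_1(R_0^+)\to H_1(W^+)$ is not onto, so $W^+$ is not a product.

The curve $b^+$ is isotopic into $F$, so $\varphi$ does not vanish on $H_1(W^-)$. If $W^-$ contained a product disc, then $\varphi$ would vanish on $H_1(W^-)$: this follows from \eqref{phi} in case (P1), and from \eqref{phi} and Lemma \ref{companion}(2) in case (P2). So $W^-$ contains no product disc. In particular it is not a product, and $F$ is essential.

Since $\gamma_n$ also has an essential spanning torus, Lemma \ref{rectangle} applies. The product disc it gives must lie in $W^+$, and (P2) holds for it. So a curve meeting $J$ once has a companion on the positive side of $S_0$. This contradicts Lemma \ref{companion}(3).
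\end{proof}

The next proof uses the infinite cyclic cover in the manner of Kakimizu \cite{kakimizu}; compare the genus one arguments of Sakuma and Shackleton \cite{ss}.

\begin{lemma}\label{disjoint}
Two clean Seifert tori $F_1,F_2$ of a genus one knot $C$ can be isotoped to be disjoint in $M_C$.
\end{lemma}

\begin{proof}
Isotope the surfaces to have disjoint boundaries and the least possible number of intersection curves. Each of these curves is essential in both surfaces.

We claim that none is boundary parallel in either surface. By \cite[Corollary 8.3]{gabai3}, each $F_i$ caps off to an incompressible torus in the $0$-surgery on $C$. So a curve of intersection is boundary parallel in $F_1$ if and only if it is boundary parallel in $F_2$. Suppose that such curves exist, and take one that is outermost in $F_1$. It cuts off annuli $B_i\subset F_i$, and $B_1\cup B_2$ is an embedded annulus of slope zero. This annulus is therefore boundary parallel in $M_C$. The solid torus that it cuts off cannot contain the incompressible once-punctured torus $F_2\setminus B_2$. Pushing $B_2$ across this solid torus and past $B_1$ reduces the intersection. This proves the claim. Hence the intersection curves are non-separating and mutually parallel in each surface.

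Suppose that $F_1\cap F_2\neq\emptyset$, and choose intersecting lifts $\widetilde F_1$ and $\widetilde F_2$ to the infinite cyclic cover of $M_C$. Each lift separates the cover, and we say that its positive side lies above it. After exchanging the indices if necessary, $\partial\widetilde F_1$ lies below $\widetilde F_2$. Replace $\widetilde F_2$ by the highest lift of $F_2$ that meets $\widetilde F_1$.

A component of the part of $\widetilde F_1$ above $\widetilde F_2$ misses $\partial\widetilde F_1$, so it is an annulus. It projects to an annulus $B\subset F_1$ whose interior misses $F_2$, and which meets $F_2$ from the positive side along both boundary curves. These curves cobound an annulus $A\subset F_2$, and the torus $A\cup B$ bounds a region $U$ on the positive side of $A$. Since $F_2$ is clean, the core of $A$ generates $\pi_1(U)$. So $A$ is parallel to $B$, and pushing $A$ across $U$ reduces the intersection. This is a contradiction.
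\end{proof}

We finish with a theorem of McCullough \cite[Theorem 1]{mccullough}, which was applied to cosmetic crossings in \cite{bk2}. We need the following special case. Suppose that a homeomorphism of a compact orientable 3-manifold restricts on the boundary, up to isotopy, to a non-zero power of the Dehn twist along a single essential curve. Then that curve bounds a disc in the manifold.

\begin{theorem}\label{genusone}
An oriented knot of genus one admits no cosmetic generalized crossing change of any order.
\end{theorem}

\begin{proof}
Assume \eqref{standing}, and let $f$ be an orientation-preserving diffeomorphism of $S^3$ that carries the oriented knot $K_0$ to $K_n$.

We first show that $F=f^{-1}(S_n)$ is isotopic to $S_0$. Suppose not. Then $S_0$ and $S_n$ are clean by Lemma \ref{clean}, and hence $F$ is clean. By Lemma \ref{disjoint} we may take $F$ to be an essential spanning torus for $\gamma_0$. The curve $\gamma_n$ has an essential spanning torus as well. So Lemma \ref{rectangle} gives a product disc in $W^+$ or $W^-$, and (P2) holds for it. If it lies in $W^+$, then $S_0$ is not clean. If it lies in $W^-$, then $F$ is not clean, because $W^-$ is on the positive side of $F$. Both are contradictions.

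We may therefore assume that $f(S_0)=S_n$. The matrix $V_j$ has rank one. So, up to isotopy and orientation, $J$ is the only non-separating curve on $S_j$ whose positive push-off is null-homologous in $N$. It follows that $f(J)$ is isotopic to $J$ on $S_n$. Up to isotopy, $\alpha$ is the only essential arc that misses $J$, and $L$ is the boundary of a small disc that meets $S_j$ transversely along $\alpha$. Thus, after a further isotopy, $f(L)=L$.

Compose $f$ with the inverse of the twisting homeomorphism $M_{K_0\cup L}\to M_{K_n\cup L}$. This gives a homeomorphism $g$ of $M_{K\cup L}$. It preserves the oriented meridian and longitude of $K$, so it is isotopic to the identity on $\partial\eta(K)$. On $\partial\eta(L)$, the map $f$ acts on homology by $\pm1$, and the twisting homeomorphism is the $n$-th power of a Dehn twist along the longitude. So $g^2$ restricts on $\partial M_{K\cup L}$ to the $2n$-th power of a Dehn twist along the longitude of $L$. By McCullough's theorem this longitude bounds a disc in $M_{K\cup L}$. Then $L$ is nugatory, contrary to \eqref{standing}.
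\end{proof}

\section{Further obstructions: complex volume}\label{sec:volume}

We now drop assumption \eqref{standing} and turn to knots of arbitrary genus. We first prove estimates for Dehn fillings of one cusp of a hyperbolic manifold, with constants that do not depend on the manifold.

Let $Z$ be a compact oriented 3-manifold whose interior has a complete hyperbolic metric of finite volume, and let $T$ be a boundary torus. Identify $H_1(T;\RR)$ with $\CC$ by means of the Euclidean structure on the cusp, scaled to have area one. Thus $\abs{w}$ is the \emph{normalized length} of $w$. If $w$ is a primitive integral class, $Z(w)$ denotes the corresponding filling.

We use the following results of Hodgson and Kerckhoff \cite[Theorems 1.2 and 1.4]{hk}, leaving all cusps other than $T$ complete. For every $w$ with $\abs{w}>7.5832$ there is a hyperbolic structure on $\operatorname{int}Z$ whose complex length map
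$$h_w\colon H_1(T;\RR)\to\CC$$
is an $\RR$-linear isomorphism with $h_w(w)=2\pi i$. It is reached by deforming the complete structure along the ray from $\infty$ to $w$. At every stage of this deformation, $w$ is a local coordinate on the space of such structures. If $w$ is primitive integral and $s\abs{w}>7.5832$, then the structure at $sw$ completes to a cone-manifold structure on $Z(w)$ with cone angle $2\pi/s$.

These structures therefore form a connected family parametrized by $w$, with the complete structure at $w=\infty$. Since completeness of the other cusps is a holomorphic condition, the family is a Riemann surface on which $h_w(z)$ is holomorphic for each fixed $z$. Put
$$\Omega=\{w:\abs{w}>7.6\}\cup\{\infty\},\qquad h_w(z)=A(w)z+B(w)\bar z .$$
The functions $A$ and $B$ are holomorphic on $\Omega$. The involution $w\mapsto-w$ is holomorphic and changes their signs. Near $\infty$ this is Thurston's deformation space \cite{thurston, nz}, so $A$ has a simple zero at $\infty$ and $B/A$ vanishes there. The determinant $\abs{A}^2-\abs{B}^2$ of $h_w$ is positive near $\infty$ and non-zero for $w\neq\infty$. Hence $\abs{B}<\abs{A}$ for $w\neq\infty$.

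\begin{lemma}\label{schwarz}
If $\abs{w}\geq52$, then $\abs{B(w)}\leq\abs{A(w)}/9$.
\end{lemma}

\begin{proof}
The surface $\Omega$ is simply connected, and it is relatively compact in the non-compact family above. So there is a conformal map $\zeta$ from $\Omega$ onto the unit disc with $\zeta(\infty)=0$, and $\zeta$ is odd. The function $B/A$ is holomorphic, even, bounded by $1$ and zero at $\infty$. By the Schwarz lemma, $\abs{B/A}\leq\abs{\zeta}^2$.

The equation $Aw+B\bar w=2\pi i$ gives
\begin{equation}\label{twosided}
(\abs{A}-\abs{B})\abs{w}\leq2\pi\leq(\abs{A}+\abs{B})\abs{w}.
\end{equation}
In particular $\abs{A}\geq\pi/\abs{w}$, and $\abs{w}\to 7.6$ as $\abs{\zeta}\to1$. The function $A/\zeta$ has no zeros, so the minimum principle gives $\abs{A}\geq\pi\abs{\zeta}/7.6$ on $\Omega$. On the circle $\abs{\zeta}=1/3$, the left inequality in \eqref{twosided} now yields
$$\abs{w}\leq\frac{2\cdot7.6}{\frac13\cdot\frac89}=51.3 .$$
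The set $\{\abs{w}\geq52\}\cup\{\infty\}$ is connected, contains $\infty$ and misses this circle. So $\abs{\zeta}<1/3$ on it, and the lemma follows.
\end{proof}

Let $\Vert\cdot\Vert$ denote simplicial volume, scaled to agree with volume on hyperbolic manifolds.

\begin{lemma}\label{volume}
Let $w$ and $w'$ be primitive integral classes with $\abs{w}<74$ and $\abs{w'}\geq93$. Then $\Vert Z(w)\Vert<\Vert Z(w')\Vert$.
\end{lemma}

\begin{proof}
Consider the cone-manifolds along the ray through a primitive integral class. Let $\delta(r)$ be the volume of $Z$ minus the volume of the cone-manifold at distance $r>7.6$ from the origin. The product of the cone angle and the core length is $\det h=\abs{A}^2-\abs{B}^2$. So the Schl\"afli formula gives
$$\delta(r)=\int_r^\infty\frac{\abs{A}^2-\abs{B}^2}{2t}\,dt ,$$
where the integrand is evaluated at distance $t$ along the ray. In particular $\delta$ is decreasing. For $t\geq52$, Lemma \ref{schwarz} and \eqref{twosided} show that $\abs{A}^2-\abs{B}^2$ lies between $\frac45$ and $\frac54$ times $4\pi^2/t^2$. Hence
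$$\frac{4\pi^2}{5r^2}\leq\delta(r)\leq\frac{5\pi^2}{4r^2}\qquad\text{for } r\geq52 .$$

The manifold $Z(w')$ is hyperbolic, so $\Vert Z(w')\Vert\geq\Vol(Z)-5\pi^2/(4\cdot93^2)$. Choose an integer $k\geq1$ with $7.6<k\abs{w}<74$. The structure at $kw$ is a hyperbolic orbifold with underlying space $Z(w)$. A manifold cover of this orbifold of finite degree $d$ maps properly to $Z(w)$ with degree $d$. Therefore
$$\Vert Z(w)\Vert\leq\Vol(Z)-\delta(k\abs{w})\leq\Vol(Z)-\frac{4\pi^2}{5\cdot74^2}.$$
It remains to note that $93>\frac54\cdot74$.
\end{proof}

The \emph{complex volume} $\Vol_\CC=\Vol+i\CS\in\CC/i\pi^2\ZZ$ is an invariant of oriented hyperbolic 3-manifolds of finite volume. Let $\mu,\lambda$ be a basis of $H_1(T;\ZZ)$ with $\operatorname{Im}(\lambda/\mu)>0$, and put
$$w_j=\mu+j\lambda,\qquad u=h_w(\mu),\qquad v=h_w(\lambda).$$
If $j$ is an integer and $w_j\in\Omega$, then the core of $Z(w_j)$ has complex length $-v(w_j)$. The Neumann--Zagier--Yoshida formula states that
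\begin{equation}\label{yoshida}
\Vol_\CC(Z(w_j))\equiv\Vol_\CC(Z)+G(w_j),\qquad G(w)=\frac{\pi}{2}\,v+\frac1{4i}\int_\infty^w(v\,du-u\,dv).
\end{equation}
See \cite[Theorem 2]{nz} and \cite[Theorem 2]{yoshida}, and see \cite{kk} for its validity along arbitrary paths of representations. The function $G$ is single valued because $\Omega$ is simply connected.

\begin{lemma}\label{complexvolume}
Suppose that $\abs{\lambda}\leq7.6$, that $n\neq0$ is an integer, and that $\abs{w_0},\abs{w_n}\geq74$. Then $\Vol_\CC(Z(w_0))\neq\Vol_\CC(Z(w_n))$.
\end{lemma}

\begin{proof}
Let $j$ vary over the reals. Wherever $w=w_j$ lies in $\Omega$ we have $u=2\pi i-jv$, and substituting this into \eqref{yoshida} gives
$$dG=\frac i4\,v^2\,dj .$$
From $v=A\lambda+B\bar\lambda$ and $2\pi i=Aw+B\bar w$ we obtain
$$v=\frac{2\pi i\lambda}{w}\,\rho,\qquad\text{where}\qquad \rho=\frac{1+(B/A)\,\bar\lambda/\lambda}{1+(B/A)\,\bar w/w}.$$
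Put $y=1/w$. Since $dw=\lambda\,dj$, we get $dG=i\pi^2\lambda\,\rho^2\,dy$. If $\abs{w}\geq52$, then Lemma \ref{schwarz} gives $\abs{\rho-1}\leq\frac14$, and so $\abs{\rho^2-1}\leq\frac9{16}$.

The points $y_j=1/w_j$, for $j\in\RR\cup\{\infty\}$, form a circle. Let $\Gamma$ be an arc of this circle from $y_0$ to $y_n$ that is at most a semicircle. It may pass through $y=0$, which is the complete structure. The length of $\Gamma$ is at most $\frac\pi2\abs{y_n-y_0}$, and $\Gamma$ lies in the disc with diameter $[y_0,y_n]$. So on $\Gamma$ we have
$$\abs{y}\leq\big(\abs{y_0}^2+\abs{y_n}^2\big)^{1/2}\leq\sqrt2/74<1/52 .$$
It follows that
$$\abs{\int_\Gamma\rho^2\,dy-(y_n-y_0)}\leq\frac{9\pi}{32}\abs{y_n-y_0}<\abs{y_n-y_0}.$$
Consequently
$$0<\abs{G(w_n)-G(w_0)}<2\pi^2\abs{\lambda}\abs{y_n-y_0}\leq2\pi^2\cdot7.6\cdot\tfrac{2}{74}<\pi^2 ,$$
and the lemma follows from \eqref{yoshida}.
\end{proof}

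To pass to knots we need a theorem of Kouno, Motegi and Shibuya \cite{kms}. If a knot lies in a knotted solid torus with wrapping number at least two, then any non-zero number of full twists along a meridian disc of the solid torus changes the knot type.

\begin{lemma}\label{jsj}
Suppose that a crossing circle $L$ of a knot $K$ supports a cosmetic generalized crossing change. Then the JSJ piece $Z$ of $M_{K\cup L}$ that contains $\partial\eta(L)$ is hyperbolic, and the longitude $\lambda$ of $L$ has normalized length at most $7.6$ in $Z$.
\end{lemma}

\begin{proof}
Since $L$ is not nugatory, $M_{K\cup L}$ is irreducible and the pair of pants $P=D\cap M_{K\cup L}$ is incompressible. Isotope $P$ to meet the JSJ tori minimally. Each curve of intersection is parallel in $P$ either to $L$ or to a meridian of $K$. Let $P_0$ be the component of $P\cap Z$ that meets $\partial\eta(L)$. It is an annulus or a pair of pants.

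Suppose that $P_0$ is an annulus, and let $T'$ be the JSJ torus containing its other end. The curves of $P\cap T'$ are parallel on $T'$, so they all have linking number zero with $K$. Hence they are all parallel to $L$ in $P$. The innermost one bounds a disc $D'\subset D$, which is a meridian disc of a solid torus $V\supset K$ with $\partial V=T'$.

If $L\subset V$, then $V$ is knotted because $T'$ is incompressible. If $L\not\subset V$ and $V$ were unknotted, then $P_0$ would exhibit $L$ as a core of the complementary solid torus, and $T'$ would be boundary parallel. So $V$ is knotted in both cases. The wrapping number of $K$ in $V$ is $0$ or $2$, and it is not $0$ because $L$ is not nugatory. Twisting along $D$ has the same effect as twisting along $D'$. This contradicts the theorem of \cite{kms}.

So $P_0$ is a pair of pants. Suppose that $Z$ is Seifert fibered. Then $P_0$ is horizontal, so $P\cap Z$ has no annulus components and equals $P_0$. The two boundary curves of $P_0$ other than $\lambda$ then lie on the torus of $\partial Z$ that faces $K$. They have opposite linking numbers with $K$, so they cancel in the homology of that torus. Thus a regular fiber has algebraic intersection number zero with $P_0$. But a fiber on $\partial\eta(L)$ has non-zero intersection number with $\lambda$, since $P_0$ is horizontal. This contradiction shows that $Z$ is hyperbolic.

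Finally, $P_0$ caps off in $Z(\lambda)$ to an annulus that meets the core of the filling once, and is therefore non-separating. So $Z(\lambda)$ is not hyperbolic, and $\abs{\lambda}\leq7.6$.
\end{proof}

\begin{theorem}\label{largeorder}
No oriented knot in $S^3$ admits a cosmetic generalized crossing change of order at least $7000$.
\end{theorem}

\begin{proof}
Suppose that $L$ is not nugatory and that $K_n\cong K$ with $n\neq0$. Let $Z$ be as in Lemma \ref{jsj}, and let $\mu,\lambda$ be the meridian and longitude of $L$, with $\operatorname{Im}(\lambda/\mu)>0$. After reversing the direction of twisting if necessary, $M_{K_j}$ is obtained from $M_{K\cup L}$ by replacing $Z$ with $Z(w_j)$.

Suppose first that $\abs{w_0},\abs{w_n}\geq74$. Then $Z(w_0)$ and $Z(w_n)$ are hyperbolic. For $j\in\{0,n\}$, the hyperbolic JSJ pieces of $M_{K_j}$ are $Z(w_j)$ and the hyperbolic pieces of $M_{K\cup L}$ other than $Z$. Since $K_0\cong K_n$, the oriented manifolds $Z(w_0)$ and $Z(w_n)$ are homeomorphic. This contradicts Lemma \ref{complexvolume}.

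So one of the two classes, say $w_0$, has normalized length less than $74$. Simplicial volume is subadditive under gluing along tori, and additive when the tori are incompressible \cite{thurston, soma}. Hence
$$\Vert M_{K_j}\Vert\leq\Vert Z(w_j)\Vert+\Vert M_{K\cup L}\Vert-\Vert Z\Vert ,$$
with equality when $Z(w_j)$ is hyperbolic. If $\abs{w_n}\geq93$, then Lemma \ref{volume} gives $\Vert M_{K_0}\Vert<\Vert M_{K_n}\Vert$, which is impossible. So $\abs{w_n}<93$.

The parallelogram spanned by $w_0$ and $w_n$ has area $\abs{n}$. Therefore
$$\abs{n}\leq\abs{w_0}\abs{w_n}<74\cdot93<7000 . \qedhere$$
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Whitehead doubles}
A non-trivial Whitehead double has genus one, whatever its companion, twisting and clasp. Theorem \ref{genusone} therefore gives the following.

\begin{corollary}
No non-trivial Whitehead double admits a cosmetic generalized crossing change.
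\end{corollary}

The untwisted doubles have trivial Alexander polynomial, so they are not covered by the main theorem of \cite{ito}. Doubles of prime, non-cable knots were treated in \cite{bk2}.

\subsection{Pretzel knots}
For odd $p,q,r$, the pretzel knot $P(p,q,r)$ bounds a Seifert torus. Its Alexander polynomial is trivial exactly when $pq+qr+rp=-1$.

\begin{corollary}
No non-trivial pretzel knot $P(p,q,r)$ with $p,q,r$ odd admits a cosmetic generalized crossing change.
\end{corollary}

In particular this covers the knots $P(4k+1,4k+3,-2k-1)$ for all $k$. Ito \cite{ito} had excluded cosmetic crossings for them when $k\equiv1,2\pmod4$.

\subsection{Twist families}
A crossing circle that is not nugatory for $K$ is not nugatory for any $K_j$. So Theorems \ref{genusone} and \ref{largeorder} apply to every member of the family.

\begin{corollary}
Let $L$ be a non-nugatory crossing circle of any knot. If $K_i\cong K_j$ with $i\neq j$, then $\abs{i-j}<7000$ and $K_i$ does not have genus one.
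\end{corollary}

The proof of Theorem \ref{largeorder} also restricts ordinary crossing changes in every genus.

\begin{corollary}
If $L$ supports a cosmetic crossing change on $K$, then $\partial\eta(L)$ lies in a hyperbolic JSJ piece of $M_{K\cup L}$, and the meridian of $L$ has normalized length less than $93$ in that piece.
\end{corollary}

\end{document}
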